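\documentclass[]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Regularity and relaxation after blow-up\\ for an excitatory integrate-and-fire network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we consider the mean-field equation for an excitatory network of noisy leaky integrate-and-fire neurons. This is a Stefan-like problem whose solutions may blow up, and are then continued through avalanches in which a positive fraction of the network fires at once. We assume that the connectivity $b$, the threshold $V_F$ and the reset potential $V_R$ satisfy $0<b<\min\{V_F,V_F-V_R\}$. We prove that every solution is classical after the time $\log(V_F/(V_F-b))$ and converges exponentially to the unique steady state. This holds for every initial law with finite mean, every noise level and every choice of the avalanches. If $V_R\geq0$, the result covers the whole range of $b$ in which physical solutions have been constructed, and the rate is optimal. We deduce that large finite networks are asynchronous at large times. The proofs combine barriers at the free boundary with a maximum principle for the firing rate.
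\end{abstract}

\section{Introduction}
In this paper we ask what a large network of excitatory neurons does after it has synchronized. Each neuron is described by its membrane potential, measured from the resting value. The potential decays at unit rate and is perturbed by noise. When it reaches the threshold $V_F$, the neuron emits a spike and its potential drops by $\ell=V_F-V_R>0$. In a network of $n$ neurons, each spike raises all the potentials by $b/n$, where $b>0$ is the connectivity.

As $n\to\infty$, the density $p(t,v)$ of the potentials and the firing rate $N(t)$ formally solve the nonlinear noisy leaky integrate-and-fire equation
\begin{equation}\label{pde}
\begin{cases}
\partial_tp+\partial_v\big[(-v+bN(t))p\big]-a\,\partial_v^2p=N(t)\,\delta_{V_R}& v<V_F,\\
p(t,V_F)=0,\qquad N(t)=-a\,\partial_vp(t,V_F),
\end{cases}
\end{equation}
where $a>0$ is the noise level. The flux through the threshold reinforces the drift towards it. For this reason $N$ can become infinite in finite time, however small $b$ is. In order to go beyond that time one replaces $N$ by the mean number of spikes $m(t)$, which is allowed to jump.

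\begin{definition}\label{def.sol}
Let $B$ be a Brownian motion on a filtered probability space. A \emph{solution} is a pair $(X,M)$ of adapted c\`adl\`ag processes with $\E|X_0|<\infty$, where $M$ is integer-valued and non-decreasing, $M_0=0$ and $m(t):=\E M_t<\infty$, such that almost surely, for all $t\geq0$,
\begin{gather}
X_t=X_0-\int_0^tX_r\,dr+b\,m(t)+\sqrt{2a}\,B_t-\ell M_t,\label{sde}\\
X_t<V_F,\qquad\text{and}\qquad X_t\geq V_R\ \text{ if $M$ jumps at time $t$.}\label{rule}
\end{gather}
\end{definition}

Condition \eqref{rule} says that the neuron spikes exactly as often as is needed to keep it below the threshold. Where $m$ is continuous, a spike takes the potential from $V_F$ to $V_R$. A jump of $m$ is called an \emph{avalanche}. The \emph{physical solutions} of Delarue, Inglis, Rubenthaler and Tanr\'e \cite{DIRT2} are solutions in this sense which obey an additional rule for the size of the avalanches. We will not need that rule.

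Neurons which fire together are reset close to one another, so they might fire together again. The problem is thus to decide whether blow-ups recur forever, or whether the network relaxes to a constant firing rate.

\subsection{Summary of previous results}
The model goes back to Brunel and Hakim \cite{BH}, and we refer to \cite{CR} for a survey of its mathematical theory. C\'aceres, Carrillo and Perthame \cite{CCP} studied the steady states and proved that, for every $b>0$, data concentrated near $V_F$ blow up. In \cite{CGGS} the equation was transformed into a Stefan-like problem, and classical solutions were shown to exist as long as $N$ stays finite. For large $b$ all of them blow up \cite{RS}.

For $b>0$, global existence without blow-up is proved in \cite{DIRT1} when $b$ is small in terms of the initial datum. Convergence to the steady state is known for small $b$ and suitable data \cite{CPSS}, and in a neighborhood of a linearly stable steady state \cite{CCRL}. In \cite[Section 1]{CCRL} the stability of the steady state for all $0<b<\ell$ is listed as expected behavior, supported by simulations with $V_R=1$ and $V_F=2$.

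Physical solutions were constructed in \cite{DIRT2} for $0<b<\ell$ as limits of finite networks, for initial data which have all moments and stay away from $V_F$. Other continuations after blow-up are proposed in \cite{DPSZ,DZ}. C\'aceres and Ramos-Lora \cite{CRL} studied numerically what happens after synchronization, and observed that weakly connected networks return to the steady state. To our knowledge this has not been proved for any $b>0$, and it was not known whether the blow-ups ever stop.

Without leak and reset the equation becomes the supercooled Stefan problem, whose regularity between blow-ups is analyzed in \cite{DNS,HLS}. There the density is at most $Ct^{-1/2}$, which excludes late jumps (cf. \cite{LS}). No such decay is available for \eqref{pde}, since the mass is conserved.

In the inhibitory case $b<0$ there is no blow-up \cite{CGGS,CPSS}. Global convergence for all $b<0$ has been obtained very recently in \cite{Inh}, by an argument which, like ours, works with a tail of the distribution. For inhibitory networks with a large delay see \cite{RiS}.

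Our method starts from the work of Dematt\`e and Vel\'azquez \cite{DV} on a Stefan problem with radiation. They bound the speed of the interface by a closed loop of estimates. A bound on the speed turns an exponential profile attached to the interface into a barrier. The barrier bounds the flux, and the flux gives back the bound on the speed, provided that the amplitude of the data is below a threshold. We run this loop twice. Locally in time we use their exponential profile, in a strip so thin that the amplitude is small. Globally in time we use a barrier built from the solution itself, for which no restriction on the amplitude is needed.

\subsection{Main results and plan of the paper}
Throughout the paper we assume
\begin{equation}\label{hyp}
0<b<\min\{V_F,\ell\}.
\end{equation}
If the reset potential is not below the resting potential, i.e. $V_R\geq0$, this is the full range $0<b<\ell$ of \cite{DIRT2}. We define
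\begin{equation}\label{constants}
\mu_0=\sup_{x\geq0}\big(b\,\Pp(X_0\geq V_F-x)-x\big),\qquad
T_*=\log\Big(1+\frac{\mu_0}{V_F-b}\Big),\qquad
\kappa=\min\Big\{1,\frac{V_F-b}{\ell-b}\Big\}.
\end{equation}
Since $0\leq\mu_0\leq b$, we have $T_*\leq\log\frac{V_F}{V_F-b}$ for every initial law. Neither $T_*$ nor $\kappa$ depends on the noise level.

\begin{theorem}[Eventual regularity]\label{thm.reg}
For every solution, $m$ is continuously differentiable on $(T_*,\infty)$. On this interval $X_t$ has a density $p(t,\cdot)$ which solves \eqref{pde} classically with $N=m'$. In particular, if $b\,\Pp(X_0\geq V_F-x)\leq x$ for all $x\geq0$, there is no blow-up at any positive time.
\end{theorem}

\begin{theorem}[Global convergence]\label{thm.conv}
Problem \eqref{pde} has exactly one stationary probability density $p_\infty$. Let $N_\infty$ be its firing rate. For every $\eps>0$ there is a constant $C_\eps$, depending only on $\eps,a,b,V_R,V_F$, such that every solution satisfies
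\begin{equation}\label{rate}
|N(t)-N_\infty|+\|p(t,\cdot)-p_\infty\|_{L^\infty}\leq C_\eps\,(1+\E|X_0|)\,e^{-\kappa t}\qquad\text{for all }t\geq T_*+\eps.
\end{equation}
\end{theorem}

If $V_R\geq0$, then $\kappa=1$. In this case neither the rate nor the upper bound $\ell$ on $b$ can be increased, as we show at the end of Section \ref{sec.global}.

The uniformity of \eqref{rate} has a consequence for finite networks. A \emph{network of size $n$} is a family of adapted c\`adl\`ag pairs $(X^i,M^i)$, $1\leq i\leq n$, with $M^i$ integer-valued and non-decreasing and $M^i_0=0$. The pairs satisfy \eqref{sde} and \eqref{rule} with the components $B^i$ of an $n$-dimensional Brownian motion, and with $m$ replaced by $m_n=\frac1n\sum_iM^i$. The particle system of \cite{DIRT2} is of this form.

\begin{theorem}[Large networks]\label{thm.part}
Consider networks of size $n\to\infty$ with $\sup_n\frac1n\sum_i\E|X_0^i|<\infty$. Then, for every sequence $t_n\to\infty$,
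\[
\mathcal E_n:=\sup_{v\leq V_F}\Big|\frac{\#\{i:X^i_{t_n}\geq v\}}{n}-\int_v^{V_F}p_\infty\Big|
+\sup_{0\leq r\leq1}\big|m_n(t_n+r)-m_n(t_n)-N_\infty r\big|\longrightarrow0
\]
in probability.
\end{theorem}

The initial potentials may be dependent, or even all equal, and no relation between $t_n$ and $n$ is required.

The paper is organized as follows. In Subsection \ref{subs.scal} we rewrite the model as a free boundary problem. In Section \ref{sec.local} we show that the avalanches stop at time $T_*$, and we prove a local regularity result and a maximum principle for the firing rate. Theorems \ref{thm.reg} and \ref{thm.conv} are proved in Section \ref{sec.global}, and Theorem \ref{thm.part} in Section \ref{sec.part}.

\subsection{Scaling and change of frame}\label{subs.scal}
Dividing $X$, $V_R$, $V_F$ and $b$ by $\sqrt a$ changes neither \eqref{hyp} nor $m$, $T_*$ and $\kappa$. Hence we assume $a=1$. Moreover, $(X_{t_1+\cdot},M_{t_1+\cdot}-M_{t_1})$ is again a solution for every $t_1\geq0$, so we may move the origin of time.

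We remove the drift by a change of variables as in \cite{CGGS}. Let
\[
\beta_t=\sqrt2\int_0^te^r\,dB_r,\qquad y(t)=b\int_{[0,t]}e^r\,dm(r),\qquad s(t)=e^tV_F-y(t),\qquad s_R(t)=s(t)-\ell e^t,
\]
and let $\tau_k=\inf\{t:M_t\geq k\}$, $k\geq1$, be the spike times. Then \eqref{sde} is equivalent to
\begin{equation}\label{Z}
Z_t:=e^tX_t-y(t)=X_0+\beta_t-\ell\sum_{\tau_k\leq t}e^{\tau_k},
\end{equation}
and the threshold becomes the free boundary $s(t)>Z_t$. For smooth $\phi(t,\xi)$, bounded together with its derivatives, It\^o's formula gives
\begin{equation}\label{ito}
\E\phi(t,Z_t)-\E\phi(r,Z_r)=\int_r^t\E\big(\partial_t\phi+e^{2\tau}\partial_\xi^2\phi\big)(\tau,Z_\tau)\,d\tau
+\E\sum_{r<\tau\leq t}\big[\phi(\tau,Z_\tau)-\phi(\tau,Z_{\tau^-})\big].
\end{equation}
If $m$ is continuous, every jump of $Z$ goes from $s(\tau)$ to $s_R(\tau)$. The last term then equals
\[
\int_r^t\big[\phi(\tau,s_R(\tau))-\phi(\tau,s(\tau))\big]\,dm(\tau).
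\]

\subsection{Some notation}
Constants $C$ depend only on $b,V_R,V_F$ and on the quantities written as subscripts. We write $\Delta m(t)=m(t)-m(t^-)$, and likewise $\Delta M_t$. We denote by $G_{r,t}$ the density of $\beta_t-\beta_r$. It is a centered Gaussian of variance $e^{2t}-e^{2r}$, so that
\begin{equation}\label{G}
G_{r,t}(\xi)\leq\min\{(t-r)^{-1/2},|\xi|^{-1}\}.
\end{equation}

A function of $(t,v)$, defined for $v\leq V_F$ and for $t$ in an interval, is called \emph{admissible} if it has the following properties: it is continuous; it is bounded on compact time intervals; it is of class $C^{1,2}_{t,v}$ for $v\neq V_R,V_F$; and its $v$-derivative extends continuously to $v=V_R^-$, $V_R^+$ and $V_F^-$. A \emph{classical solution} of \eqref{pde} is an admissible $p$ which solves the equation for $v\neq V_R,V_F$ and satisfies
\[
p(t,V_F)=0,\qquad N(t)=-\partial_vp(t,V_F^-)=\partial_vp(t,V_R^-)-\partial_vp(t,V_R^+).
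\]

\section{Local theory}\label{sec.local}
In this section $(X,M)$ is an arbitrary solution. We begin with some bounds which are not affected by blow-ups. Let $\beta_t^*=\sup_{r\leq t}|\beta_r|$.

\begin{lemma}\label{lem.apriori}
For all $t\geq0$,
\begin{equation}\label{pathwise}
\ell M_t\leq\ell\sum_{\tau_k\leq t}e^{\tau_k}\leq V_F+|V_R|e^t+\beta_t^*+y(t),\qquad
X_t\geq-e^{-t}|X_0|-|V_R|-2e^{-t}\beta_t^*.
\end{equation}
Consequently $b\,m(t)\leq y(t)\leq Ce^t$ and $\E|X_t|\leq e^{-t}\E|X_0|+C$. Moreover, the law of $X_{t^-}$ is absolutely continuous for every $t>0$.
\end{lemma}
\begin{proof}
If $M_t=0$, \eqref{pathwise} is clear from \eqref{Z}. Otherwise let $\tau\leq t$ be the last spike time, so that $X_\tau\geq V_R$. The first bound follows from \eqref{Z} at time $\tau$. The second follows from $e^tX_t\geq e^\tau X_\tau+\beta_t-\beta_\tau$. We now take expectations. Since $\E\sum_{\tau_k\leq t}e^{\tau_k}=y(t)/b$ and $\E\beta_t^*\leq2e^t$, we obtain $(\ell/b-1)y(t)\leq Ce^t$ and the bound on $\E|X_t|$.

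Finally, each path of $M$ is constant on $[r,t)$ for some rational $r<t$, and then $Z_{t^-}=Z_r+\beta_t-\beta_r$. Each of these countably many random variables has a density, because $\beta_t-\beta_r$ is independent of $Z_r$.
\end{proof}

\subsection{End of the avalanches}
For $x\geq0$ we define
\[
D(t,x)=b\sum_{k\geq0}\Pp(X_t-k\ell\geq V_F-x)-x,
\]
and we define $D(t^-,x)$ in the same way from $X_{t^-}$. Thus $D$ is the input released by a kick of size $x$, minus the kick itself. Its analogue for the supercooled Stefan problem appears in the solvability conditions of Fasano and Primicerio \cite{FP}.

For $x<\ell$ only the term $k=0$ contributes to the sum, and replacing $x$ by $x+\ell$ adds one term. Together with \eqref{rule} and Lemma \ref{lem.apriori}, this gives, both at $t$ and at $t^-$,
\begin{equation}\label{D.prop}
D(\cdot,0)=0,\qquad D(\cdot,x)\leq b-x\ \text{ for }x<\ell,\qquad D(\cdot,x+\ell)\leq D(\cdot,x)-(\ell-b).
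\end{equation}
In particular $\sup_xD(0,x)=\mu_0$. Next, $X_{t^-}+b\Delta m(t)=X_t+\ell\Delta M_t$ and \eqref{rule} imply
\[
\#\{k\geq0:X_{t^-}+b\Delta m(t)-k\ell\geq V_F-x\}=\Delta M_t+\#\{k\geq0:X_t-k\ell\geq V_F-x\}.
\]
Taking expectations, we see that an avalanche merely translates $D$:
\begin{equation}\label{D.jump}
D(t,x)=D(t^-,x+b\Delta m(t)).
\end{equation}
The following lemma shows that the leak lowers the maximum of $D$, however irregular $m$ is.

\begin{lemma}\label{lem.touch}
Let $t>0$ and $0<x<\ell$, and let $\psi$ be a continuous function with a left derivative $\psi'(t^-)$ at $t$. Assume that
\[
D(r,x')-\psi(r)\leq D(t^-,x)-\psi(t)
\]
for all $x'\geq0$ and all $r<t$ close to $t$. Then $\psi'(t^-)\leq x-V_F$.
\end{lemma}
\begin{proof}
Let $\xi_0=s(t^-)-e^tx$, which lies strictly between $s_R(t^-)$ and $s(t^-)$. As $r\uparrow t$ we have $\Delta m(r)\to0$. Hence, for $r<t$ close to $t$, a jump of $Z$ at time $r$ consists of a single spike. It starts in $[s(r),s(r^-)]$ and has length $\ell e^r$. Therefore there are $t'<t$ and an open interval $U\ni\xi_0$ such that, for $r\in(t',t)$, we have $U\subset(s_R(r),s(r))$ and every jump of $Z$ goes from the right of $U$ to its left.

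Let $\Gamma(r,\xi)=\Pp(Z_r\geq\xi)+m(r)$. We apply \eqref{ito} to $\phi(\xi)=\int_{-\infty}^\xi\varphi$ with $\varphi\in C_c^\infty(U)$. Each spike contributes $-\int\varphi$, and so
\[
\frac{d}{dr}\int\Gamma\varphi\,d\xi=e^{2r}\int\Gamma\varphi''\,d\xi\qquad\text{on }(t',t).
\]
Thus $\Gamma$ is a bounded weak solution of $\partial_r\Gamma=e^{2r}\partial_\xi^2\Gamma$. It is weakly continuous in $r$ and monotone in $\xi$, so it coincides everywhere with its smooth representative. By interior estimates it extends smoothly to $r=t$. Since $Z_{t^-}$ has no atoms, its value there is $\Pp(Z_{t^-}\geq\xi)+m(t^-)$.

Integrating by parts, we have $e^{-r}y(r)-bm(r)=-\int_0^re^{-\tau}y(\tau)\,d\tau$. Hence on $(t',t)\times U$
\[
\tilde D(r,\xi):=D\big(r,e^{-r}(s(r)-\xi)\big)=b\,\Gamma(r,\xi)-V_F+e^{-r}\xi-\int_0^re^{-\tau}y(\tau)\,d\tau.
\]
The right-hand side extends to $r=t$, with value $D(t^-,x)$ at $(t,\xi_0)$. By assumption, $\tilde D-\psi$ has a local maximum for $r\leq t$ at this point. Therefore $\partial_\xi^2\Gamma(t,\xi_0)\leq0$ and
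\[
\psi'(t^-)\leq\partial_r\tilde D(t^-,\xi_0)=b\,e^{2t}\partial_\xi^2\Gamma(t,\xi_0)-e^{-t}\big(\xi_0+y(t^-)\big)\leq x-V_F.\qedhere
\]
\end{proof}

\begin{prop}\label{prop.nojump}
We have $D(t,\cdot)\leq0$ for $t\geq T_*$, and $\Delta m(t)=0$ for $t>T_*$.
\end{prop}
\begin{proof}
Let $\psi(t)=\big((V_F-b+\mu_0)e^{-t}-(V_F-b)\big)_+$. Then $\psi(0)=\mu_0$, $\psi=0$ on $[T_*,\infty)$, and
\begin{equation}\label{psi}
\psi'(t^-)\geq b-V_F-\psi(t)\qquad\text{for all }t>0.
\end{equation}
Suppose that $\gamma=\sup_{t\leq T,\,x\geq0}(D-\psi)$ is positive for some $T$. By \eqref{D.prop} there is a maximizing sequence $(t_j,x_j)\to(t,x)$ with $x_j\in[0,b]$. We may assume that either $t_j\geq t$ for all $j$ or $t_j<t$ for all $j$. Then $X_{t_j}$ converges to $X_t$ or to $X_{t^-}$, and Fatou's lemma gives
\[
D(t,x)\geq\psi(t)+\gamma\qquad\text{or}\qquad D(t^-,x)\geq\psi(t)+\gamma.
\]
In both cases $t>0$. By \eqref{D.jump} and \eqref{D.prop} we may change $x$ so that the second inequality holds with $x\in[0,\ell)$. Then \eqref{D.prop} forces $0<x\leq b-\psi(t)-\gamma$. Lemma \ref{lem.touch} yields $\psi'(t^-)\leq b-V_F-\psi(t)-\gamma$, which contradicts \eqref{psi}. Hence $D\leq\psi$.

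Let now $t>T_*$. If $D(t^-,x)\geq0$ for some $x\in(0,\ell)$, then $x\leq b$, and Lemma \ref{lem.touch} with $\psi=0$ gives $0\leq b-V_F$. This is false. By \eqref{D.prop} we conclude that $D(t^-,x)<0$ for all $x>0$. On the other hand, \eqref{D.jump} gives $D(t^-,b\Delta m(t))=D(t,0)=0$. Thus $\Delta m(t)=0$.
\end{proof}

\subsection{Regularity}
The absence of avalanches does not yet exclude an infinite firing rate. In this subsection we assume only that $m$ is continuous. Then $Z_t$ has a density $w(t,\cdot)$ for $t>0$, which vanishes for $\xi>s(t)$. The density of $X_t$ is
\[
p(t,v)=e^tw\big(t,s(t)-e^t(V_F-v)\big).
\]
Applying \eqref{ito} to $\phi(\tau,\cdot)=G_{\tau,t}*\varphi$ with $\varphi\in C_c^\infty(\R)$, we obtain for $0\leq r<t$
\begin{equation}\label{duhamel}
w(t,\xi)=\E\,G_{r,t}(\xi-Z_r)+\int_r^t\big[G_{\tau,t}(\xi-s_R(\tau))-G_{\tau,t}(\xi-s(\tau))\big]\,dm(\tau).
\end{equation}
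Identities and inequalities for $w$ are meant for every $t$ and almost every $\xi$.

Since the free boundary need not have a speed, we attach the exponential barrier of \cite{DV} to a curve $\bar s$ lying outside it.

\begin{lemma}\label{lem.barrier}
Let $A>0$, $\Lambda\geq2/\ell$ and $0<t_1<t_2$. Let $\bar s\geq s$ be continuous on $[t_1,t_2]$, with $\bar s(t)+\Lambda t/2$ non-decreasing, and write $z=\bar s(t)-\xi$. Assume that $w\leq A$ in the strip $\{t_1\leq t\leq t_2,\ 0\leq z\leq1/\Lambda\}$. Then $w\leq2A\Lambda z$ holds in this strip
\begin{itemize}
\item[(a)] for all $t\geq t_1+3/\Lambda^2$;
\item[(b)] for all $t$, provided that $w\leq A\Lambda z$ in the strip at time $t_1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\varphi_\eta\geq0$ be a mollifier supported in $[-\eta,\eta]$, and let $w_\eta(t,\xi)=\E\varphi_\eta(\xi-Z_t)$. The functions $w_\eta$ and $\partial_\xi^2w_\eta$ are continuous. We put $z_\eta=z+\eta$, and in the region $0\leq z_\eta\leq1/\Lambda$ we compare $w_\eta$ with
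\[
\bar w=2A\big(1-e^{-\Lambda z_\eta}\big)+\vartheta A\big(1-\tfrac13\Lambda^2(t-t_1)\big)_+,
\]
where $\vartheta=1$ in case (a) and $\vartheta=0$ in case (b).

In this region $w_\eta\leq A$, and $w_\eta=0$ where $z_\eta=0$. In case (b) we also have $w_\eta\leq A\Lambda z_\eta$ at time $t_1$. Since $u\leq2(1-e^{-u})$ on $[0,1]$, it follows that $w_\eta\leq\bar w$ on the parabolic boundary.

Suppose that $w_\eta-\bar w$ has a positive maximum at $(t,\xi)$. There $\xi-\eta\geq s(t)-\ell/2>s_R(t)$. Hence for $r$ close to $t$ the jump term in \eqref{ito} is non-positive, and
\[
\limsup_{r\uparrow t}\frac{w_\eta(t,\xi)-w_\eta(r,\xi)}{t-r}\leq e^{2t}\partial_\xi^2w_\eta\leq e^{2t}\partial_\xi^2\bar w\leq-2A\Lambda^2e^{-\Lambda z_\eta}.
\]
On the other hand, $\bar s(r)\leq\bar s(t)+\Lambda(t-r)/2$ gives
\[
\liminf_{r\uparrow t}\frac{\bar w(t,\xi)-\bar w(r,\xi)}{t-r}\geq-A\Lambda^2e^{-\Lambda z_\eta}-\tfrac13A\Lambda^2.
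\]
At a maximum the first difference quotient is at least the second. Thus $e^{-\Lambda z_\eta}\leq1/3$, which is impossible because $\Lambda z_\eta\leq1$. Therefore $w_\eta\leq\bar w$, and we let $\eta\to0$.
\end{proof}

We say that a time $t_0$ is \emph{$L$-regular} if $1/L\leq t_0\leq1$ and
\[
m(t_0)-m(r)\leq L(t_0-r)\qquad\text{for all }r\in[0,t_0].
\]
This is a condition at the single time $t_0$.

\begin{prop}\label{prop.lip}
Let $t_0$ be $L$-regular. Then
\begin{itemize}
\item[(i)] $p(t_0,v)\leq C_L\min\{1,V_F-v\}$ for $v\leq V_F$;
\item[(ii)] $m$ is Lipschitz on $[t_0,t_0+\delta_L]$ with constant $C_L$, where $\delta_L>0$ depends only on $L,b,V_R,V_F$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By \eqref{duhamel} and \eqref{G},
\[
w(t_0,\cdot)\leq t_0^{-1/2}+\int_0^{t_0}(t_0-\tau)^{-1/2}dm(\tau)\leq L^{1/2}+2L.
\]
Moreover $|s(t_0)-s(r)|\leq C_L(t_0-r)$ for $r\leq t_0$. We choose $h=h_L\leq1/(2L)$ so that the oscillation of $s$ on $[t_0-2h,t_0]$ is at most $\ell/4$. Let $t\in[t_0-h,t_0]$ and $\xi\geq s(t)-\ell/2$. Then $\xi-s_R(\tau)\geq\ell/4$ for $\tau\in[t-h,t]$, and \eqref{duhamel} with $r=t-h$ gives
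\[
w(t,\xi)\leq h^{-1/2}+4m(1)/\ell\leq C_L.
\]
We apply Lemma \ref{lem.barrier}(a) on $[t_0-h,t_0]$ with $\bar s(t)=s(t_0)+\Lambda(t_0-t)/2$. Here $\Lambda=\Lambda_L\geq2/\ell$ is so large that $\bar s\geq s$ and $3/\Lambda^2\leq h$. Together with the bound on $w(t_0,\cdot)$ this gives
\begin{equation}\label{linear}
w(t_0,\xi)\leq C_L\min\{1,(s(t_0)-\xi)_+\},
\end{equation}
which proves (i).

(ii) Let $\Lambda\geq\max\{1,4/\ell\}$ be a new constant, to be chosen below. Let $\delta=\Lambda^{-2}$ and $0<h\leq\delta$. Since $y$ is continuous, there is a largest $t_h\in(t_0,t_0+\delta]$ such that
\begin{equation}\label{boot}
y(t)-y(r)\leq\Lambda h/2\qquad\text{whenever }t_0\leq r\leq t\leq t_h\text{ and }t-r\leq h.
\end{equation}
This is a bound on the speed at the time scale $h$. It implies, for all $t_0\leq r\leq t\leq t_h$,
\begin{equation}\label{boot2}
s(r)-s(t)\leq y(t)-y(r)\leq\tfrac\Lambda2(t-r+h)\leq1/\Lambda.
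\end{equation}

We first pass from the speed to the barrier. The curve
\[
\bar s(t)=\max_{t_0\leq r\leq t}\big(s(r)-\tfrac\Lambda2(t-r)\big)
\]
is continuous, and $\bar s(t)+\Lambda t/2$ is non-decreasing. Moreover $\bar s(t_0)=s(t_0)$ and $s\leq\bar s\leq s+\Lambda h/2$ on $[t_0,t_h]$. Let $t\leq t_h$ and $\xi\geq\bar s(t)-1/\Lambda$. By \eqref{boot2}, for $\tau\in[t_0,t]$ we have $\xi\geq s(\tau)-2/\Lambda$, and hence $\xi-s_R(\tau)\geq\ell/2$. Using \eqref{duhamel} with $r=t_0$, and then \eqref{linear}, \eqref{G} and \eqref{boot2}, we obtain
\[
w(t,\xi)\leq C_L\Big(\frac2\Lambda+\E|\beta_t-\beta_{t_0}|\Big)+\frac{2}{\ell\,b\,\Lambda}\leq\frac K\Lambda.
\]
Here $K$ depends on $L$ but not on $\Lambda$ or $h$, and we take it at least as large as the constant in \eqref{linear}. Lemma \ref{lem.barrier}(b) with $A=K/\Lambda$ now gives, after an integration,
\begin{equation}\label{quadratic}
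\Pp\big(\bar s(r)-Z_r\leq z\big)\leq Kz^2\qquad\text{for }r\in[t_0,t_h],\ 0\leq z\leq1/\Lambda.
\end{equation}

We now pass from the barrier to the flux. Let $r<t$ be as in \eqref{boot}. Integrating \eqref{duhamel} over $\xi>s(t)$, where $w$ vanishes, we find
\[
\int_r^t\Big[\Pp\big(\beta_t-\beta_\tau\geq s(t)-s(\tau)\big)-\Pp\big(\beta_t-\beta_\tau\geq s(t)-s_R(\tau)\big)\Big]dm(\tau)=\Pp\big(Z_r+\beta_t-\beta_r\geq s(t)\big).
\]
We have $s(t)-s(\tau)\leq e^2V_F(t-\tau)$ and $s(t)-s_R(\tau)\geq\ell/2$. Hence the bracket is at least $1/4$ if $h$ is small. On the event on the right-hand side,
\[
\bar s(r)-Z_r\leq Y:=\Lambda h+|\beta_t-\beta_r|,
\]
and $Y$ is independent of $Z_r$. By \eqref{quadratic}, the probability of that event is at most
\[
K\,\E Y^2+\Pp(Y>1/\Lambda)\leq K\,\E Y^2+\Lambda^4\,\E Y^4.
\]
Consequently
\[
y(t)-y(r)\leq be^2\big(m(t)-m(r)\big)\leq C'Kh+C_{K,\Lambda}h^2,
\]
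where $C'$ depends only on $b$.

We fix $\Lambda=\max\{1,4/\ell,8C'K\}$. For all small $h$ the last bound is at most $\Lambda h/4$, which improves \eqref{boot}. By the continuity of $y$ this forces $t_h=t_0+\delta$. Letting $h\to0$ in \eqref{boot2}, we conclude that $y$, and hence $bm$, is Lipschitz on $[t_0,t_0+\delta]$ with constant $\Lambda/2$.
\end{proof}

\begin{lemma}\label{lem.classical}
If $m$ is locally Lipschitz on an open interval, then on that interval $m$ is of class $C^1$ and $p$ is a classical solution with $N=m'$.
\end{lemma}
\begin{proof}
We work on a compact subinterval with left endpoint $r$. There $N=m'$ is bounded, and $s$ and $s_R$ are Lipschitz. For a Lipschitz curve $\gamma$, the single-layer potential
\[
V_\gamma(t,\xi)=\int_r^tG_{\tau,t}(\xi-\gamma(\tau))N(\tau)\,d\tau
\]
is bounded and continuous, and it is a smooth solution of $\partial_tV=e^{2t}\partial_\xi^2V$ away from the curve. At every Lebesgue point $t>r$ of $N$ it satisfies
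\begin{equation}\label{jump}
\partial_\xi V_\gamma(t,\gamma(t)^\pm)=\mp\tfrac12e^{-2t}N(t)+\int_r^tG_{\tau,t}'(\gamma(t)-\gamma(\tau))N(\tau)\,d\tau
\end{equation}
(cf. \cite[Chapter 8, Lemma 1]{Fr} for continuous $N$). Indeed, the difference $G'_{\tau,t}(z+\gamma(t)-\gamma(\tau))-G'_{\tau,t}(z)$ is $O((t-\tau)^{-1/2})$ uniformly in $z$, and $\tau\mapsto\mp2e^{2\tau}G'_{\tau,t}(z)$ is an approximate identity as $z\to0^\pm$. The same bound shows that the integral in \eqref{jump} is continuous in $t$. If $N$ is continuous, it also shows that the limits \eqref{jump} are locally uniform in $t$.

By \eqref{duhamel}, $w$ is the sum of a smooth solution and of $V_{s_R}-V_s$. Since $\partial_\xi w(t,s(t)^+)=0$, formula \eqref{jump} for $\gamma=s$ shows that $N$ agrees almost everywhere with a continuous function. Hence $m$, $s$ and $s_R$ are of class $C^1$, and $\partial_\xi w$ is continuous up to both sides of both curves. Its jumps are given by \eqref{jump}. As $\partial_vp=e^{2t}\partial_\xi w$, they are the ones required of a classical solution.
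\end{proof}

\subsection{Maximum principle}
In this subsection $[t_1,t_2]$ is a compact subinterval of an open interval on which the solution is classical. We define $\Theta(v)=\min\{V_F-v,\ell\}$ and
\[
F=\int_v^{V_F}p(t,u)\,du,\qquad H=\Theta-bF,\qquad J=p-\int_v^{V_F}u\,p(t,u)\,du.
\]
Notice that $H(t,v)=-D(t,V_F-v)$ for $v>V_R$, while $H\geq\ell-b$ for $v\leq V_R$. At the threshold,
\begin{equation}\label{HJ.bdry}
H=J=0,\qquad-\partial_vH=1,\qquad-\partial_vJ=N.
\end{equation}
Hence the inequality $J\leq cH$ implies $N\leq c$, and we will use multiples of $H$ as barriers for $J$. The two functions play the role of the space and time derivatives of the Baiocchi transform. Comparing them is in the spirit of the directional monotonicity used for obstacle problems \cite{Ca}. The main point here is that they solve the same linear equation, with proportional sources.

Let
\[
\LL W=\partial_tW-\partial_v^2W-(v-bN)\partial_vW+W.
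\]
For admissible $W$ we understand $\LL W$ as its pointwise value plus $\big(\partial_vW(t,V_R^-)-\partial_vW(t,V_R^+)\big)\delta_{V_R}$. Inequalities refer to both parts.

\begin{lemma}\label{lem.identity}
The functions $H$ and $J$ are admissible and satisfy
\[
\LL H=S,\qquad\LL J=NS,\qquad\text{where}\quad S=\delta_{V_R}+v\one_{\{v>V_R\}}+H.
\]
Moreover $S\geq\min\{V_F,\ell\}-b>0$ and $S-\kappa H\geq0$.
\end{lemma}
\begin{proof}
Let $Q=J-NH$. Then
\[
\partial_vQ=\partial_vp+(v-bN)p+N\one_{\{v>V_R\}}
\]
is continuous across $V_R$, and $Q=\partial_vQ=0$ at $V_F$. Equation \eqref{pde} reads $\partial_tp=\partial_v^2Q$. Integrating it over $(v,V_F)$ against $1$ and against $u$, we obtain
\[
\partial_tH=b\,\partial_vQ,\qquad\partial_tJ=\partial_v^2Q+v\partial_vQ-Q.
\]
Since $|J|\leq p+\E|X_t|$, both functions are admissible. Next, $\partial_vH=bp-\one_{\{v>V_R\}}$ and $\partial_vJ=\partial_vp+vp$ give
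\[
\partial_v^2H+v\partial_vH-H=b\,\partial_vJ-S.
\]
Therefore
\begin{align*}
\LL H&=b\,\partial_vQ-(b\,\partial_vJ-S)+bN\partial_vH=S,\\
\LL J&=-N\big(\partial_v^2H+v\partial_vH-H\big)+bN\partial_vJ=NS.
\end{align*}
The pointwise part of $S$ equals $V_F-bF$ for $v>V_R$, and $H=\ell-bF$ for $v<V_R$. Since $0\leq F\leq1$, this gives the first lower bound. It also gives the second one for $v<V_R$, because $\kappa\leq1$. For $v>V_R$ we have $H\leq\ell-bF$, so that
\[
S-\kappa H\geq V_F-\kappa\ell-(1-\kappa)bF\geq V_F-b-\kappa(\ell-b)\geq0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem.mp}
Let $W$ be admissible on $[t_1,t_2]$ with $\LL W\geq0$. If $W\geq0$ for $t=t_1$ and for $v=V_F$, then $W\geq0$.
\end{lemma}
\begin{proof}
Let $W_\eta=W+\eta e^{Kt}(1+v^2+\Theta)$ with $\eta>0$. For large $K$ we have $\LL W_\eta>0$ away from $V_R$. Also $W_\eta\to\infty$ as $v\to-\infty$. A negative minimum of $W_\eta$ cannot lie on $v=V_R$, because $\partial_vW_\eta(t,V_R^-)>\partial_vW_\eta(t,V_R^+)$. At any other negative minimum we would have $\LL W_\eta<0$. Hence $W_\eta\geq0$, and we let $\eta\to0$.
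\end{proof}

\begin{prop}[Maximum principle for the firing rate]\label{prop.comp}
Let $c(t)$ solve $c'=\kappa(N-c)$ on $[t_1,t_2]$. If $J\leq cH$ at time $t_1$, then $J\leq cH$ and $N\leq c$ on $[t_1,t_2]$. The same holds with all three inequalities reversed.
\end{prop}
\begin{proof}
Let $W=\pm(cH-J)$, with the sign chosen so that $W(t_1,\cdot)\geq0$. Let $\Phi=\pm(c-N)$ with the same sign. By \eqref{HJ.bdry} and Lemma \ref{lem.identity},
\[
\LL W=\Phi\,(S-\kappa H),\qquad W(t,V_F)=0,\qquad\Phi(t)=-\partial_vW(t,V_F).
\]
Thus $\Phi\geq0$ implies $W\geq0$, and $W\geq0$ implies $\Phi\geq0$. In order to close this loop we use the profile
\[
\zeta(v)=\frac{1-e^{-k(V_F-v)}}{2k}+\zeta_1(v).
\]
Here $\zeta_1\geq0$ is continuous, compactly supported in $(-\infty,V_F)$ and smooth up to each side of $V_R$, with $\zeta_1'(V_R^-)-\zeta_1'(V_R^+)=1$.

The pointwise part of $S-\kappa H$ is bounded. Near $V_F$ we have $\LL\zeta\geq\frac12e^{-k(V_F-v)}(k+v-bN)$. Since $N$ is bounded on $[t_1,t_2]$, we can fix $k$ so that $\LL\zeta\geq S-\kappa H$ in a neighborhood of $V_F$. Outside this neighborhood $\zeta$ has a positive lower bound and the pointwise part of $\LL\zeta$ is bounded. The Dirac masses of $\LL\zeta$ and $S$ agree. Hence, for large $K$,
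\[
\LL(e^{Kt}\zeta)\geq e^{Kt}(S-\kappa H).
\]

Let $\gamma\geq0$ be the smallest number such that $\Phi\geq-\gamma e^{Kt}$ on $[t_1,t_2]$. Then $\LL(W+\gamma e^{Kt}\zeta)\geq0$, and Lemma \ref{lem.mp} gives $W+\gamma e^{Kt}\zeta\geq0$. This function vanishes at $V_F$, and $-\zeta'(V_F)=1/2$. Therefore $\Phi\geq-\frac\gamma2e^{Kt}$, which implies $\gamma=0$. We conclude that $\Phi\geq0$ and $W\geq0$.
\end{proof}

\section{Global regularity and convergence}\label{sec.global}
In this section we prove Theorems \ref{thm.reg} and \ref{thm.conv}. The following statement contains the first of them.

\begin{theorem}\label{thm.global}
Every solution is classical on $(T_*,\infty)$, and $N(t)$ has a finite limit $N_*\geq0$ as $t\to\infty$. For $\eps\in(0,1]$ and $t\geq T_*+\eps$,
\begin{equation}\label{decay}
|N(t)-N_*|+\|J(t,\cdot)-N_*H(t,\cdot)\|_{L^\infty}\leq C_\eps(1+\E|X_0|)\,e^{-\kappa t}.
\end{equation}
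\end{theorem}

To identify the limit we use the profiles
\[
P_c(v)=c\int_{\max\{v,V_R\}}^{V_F}\exp\Big(\frac{(u-bc)^2-(v-bc)^2}{2}\Big)du,\qquad c\geq0.
\]
Integrating the stationary equation shows that the stationary probability densities are exactly the $P_c$ of mass one, and that $c$ is then the firing rate \cite{CCP}. We need the following lemma, whose proof is postponed to the end of the section.

\begin{lemma}\label{lem.steady}
There is exactly one $c=N_\infty>0$ such that $P_c$ has mass one.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.global}]
We move the origin of time to $T_*$. This only changes the constant in \eqref{decay}, because $T_*\leq C$ and $\E|X_{T_*}|\leq\E|X_0|+C$. By Proposition \ref{prop.nojump}, $m$ is now continuous and $H\geq0$ for all $t\geq0$.

We first find a regular time. By Lemma \ref{lem.apriori} we have $m(1)\leq\bar m$, where $\bar m$ depends only on $b,V_R,V_F$. Let $L=2(1+\bar m)/\eps$, and let $t_0$ minimize $m(r)-Lr$ on $[0,\eps/2]$. Then $m(t_0)-m(r)\leq L(t_0-r)$ for $r\leq t_0$. Comparing with $r=\eps/2$ gives $Lt_0\geq L\eps/2-\bar m=1$. Thus $t_0$ is $L$-regular.

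By Proposition \ref{prop.lip}(ii) there is $\delta=\delta_\eps\leq\eps/6$ such that $m$ is Lipschitz on $[t_0,t_0+3\delta]$ with constant $C_\eps$. Let $(t_0,T)$ be the largest open interval with left endpoint $t_0$ on which $m$ is locally Lipschitz. By Lemma \ref{lem.classical} the solution is classical there.

Next we place the barriers at the time $t_1=t_0+2\delta$. On $[t_0+\delta,t_1]$ consider
\[
\underline H=(t-t_0-\delta)(1-e^{v-V_F}).
\]
Since $N\geq0$, we have $\LL\underline H\leq3+V_F$. Lemmas \ref{lem.identity} and \ref{lem.mp} therefore give
\[
H(t_1,v)\geq\frac{\min\{V_F,\ell\}-b}{3+V_F}\,\delta\,(1-e^{v-V_F}).
\]
On the other hand, $t_1$ is $C_\eps$-regular. Proposition \ref{prop.lip}(i) and Lemma \ref{lem.apriori} yield
\[
|J(t_1,v)|\leq C_\eps(1+\E|X_0|)\min\{1,V_F-v\}.
\]
Hence $|J|\leq c_0H$ at time $t_1$, with $c_0=C_\eps(1+\E|X_0|)$.

Let $c_\pm$ solve $c'=\kappa(N-c)$ with $c_\pm(t_1)=\pm c_0$. By Proposition \ref{prop.comp},
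\begin{equation}\label{sandwich}
c_-H\leq J\leq c_+H\qquad\text{and}\qquad c_-\leq N\leq c_+\qquad\text{on }[t_1,T).
\end{equation}
It follows that $c_+$ is non-increasing and $c_-$ is non-decreasing. In particular $N\leq c_0$ on $[t_1,T)$.

Suppose that $T<\infty$. Since $m$ is continuous, it is Lipschitz on $[t_1,T]$. After moving the origin of time close to $T$, the time $T$ is $L'$-regular for some $L'$. By Proposition \ref{prop.lip}(ii), $m$ is then Lipschitz beyond $T$, which is a contradiction. Hence $T=\infty$. As $t_0<\eps$ and $\eps$ is arbitrary, the solution is classical for all positive times.

Finally, subtracting the equations for $c_\pm$ eliminates $N$ and gives
\[
c_+(t)-c_-(t)=2c_0\,e^{-\kappa(t-t_1)}.
\]
The two monotone functions thus have a common limit $N_*\in[c_-(t),c_+(t)]$. Since $0\leq H\leq\ell$ and $t_1\leq\eps$, estimate \eqref{decay} follows from \eqref{sandwich}.
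\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.conv}]
We may assume $\eps\leq1$. Let $W=J-N_*H$ and $v_*=bN_*$. The function
\[
q=p-W=\int_v^{V_F}(u-v_*)\,p\,du+N_*\Theta
\]
vanishes at $V_F$ and solves $\partial_vq+(v-v_*)q=-N_*\one_{\{v>V_R\}}-(v-v_*)W$. Therefore
\[
p(t,v)-P_{N_*}(v)=W(t,v)+e^{-(v-v_*)^2/2}\int_v^{V_F}(u-v_*)\,e^{(u-v_*)^2/2}\,W(t,u)\,du,
\]
and so
\begin{equation}\label{recover}
\|p(t,\cdot)-P_{N_*}\|_{L^\infty}\leq\big(2+e^{(V_F-v_*)^2/2}\big)\|W(t,\cdot)\|_{L^\infty}.
\end{equation}
The right-hand side tends to zero by \eqref{decay}. The laws of $X_t$ are tight by Lemma \ref{lem.apriori}, so $P_{N_*}$ has mass one. Lemma \ref{lem.steady} gives $N_*=N_\infty$. In particular the constant in \eqref{recover} does not depend on the solution, and \eqref{rate} follows from \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.steady}]
Let $g(z)=\int_{V_R}^{V_F}e^{zu-z^2/2}du$. As in \cite{CCP}, the substitution $v=u-z$ gives, for $c>0$,
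\begin{equation}\label{mass}
\int_{-\infty}^{V_F}P_c\,dv-1=c\int_0^\infty e^{-bcz}\big(g(z)-b\big)\,dz.
\end{equation}
Let $d=\min\{V_F,\ell\}$. For $0\leq z\leq V_F$, Jensen's inequality on $[V_F-d,V_F]$ yields
\[
g(z)\geq d\,e^{z(V_F-d/2-z/2)}\geq d>b.
\]
For $z\geq V_F$ the function $g$ decreases strictly to zero. Hence $g-b$ changes sign exactly once, from positive to negative, at some $z_0>0$. The function
\[
c\mapsto\int_0^\infty e^{bc(z_0-z)}\big(g(z)-b\big)\,dz
\]
is therefore strictly increasing. It tends to $-\infty$ as $c\to0$ and to $+\infty$ as $c\to\infty$, so it has exactly one zero.
\end{proof}

\begin{remark}
Let $V_R\geq0$. Then the bound $b<\ell$ cannot be replaced by a larger one. Indeed, $g(0)=\ell$ and $g'(0)=(V_F^2-V_R^2)/2>0$. For $b=\ell$, the right-hand side of \eqref{mass} is thus positive at some large $c$, and this remains true for $b$ slightly larger than $\ell$. For $b>\ell$ it is negative both for small and for very large $c$. Hence, for $b$ slightly larger than $\ell$, there are at least two steady states.

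The rate $\kappa=1$ is optimal as well. Given $t\geq1$, take a solution with $X_0=-Re^t$, which exists by \cite{DIRT2}. By \eqref{Z} and Lemma \ref{lem.apriori}, $X_t\leq-R+C+e^{-t}\beta_t$. For a large $R$ independent of $t$ we get $\Pp(X_t\geq V_R)\leq\frac12\int_{V_R}^{V_F}p_\infty$. Thus $\|p(t,\cdot)-p_\infty\|_{L^\infty}$ is bounded below uniformly in $t$, whereas $(1+Re^t)e^{-\lambda t}\to0$ for every $\lambda>1$.

If $V_R<0$, our results do not cover the range $V_F\leq b<\ell$, and we do not claim that the condition $b<V_F$ is optimal.
\end{remark}

\section{Large networks}\label{sec.part}
In this section we prove Theorem \ref{thm.part} by compactness. Since Theorem \ref{thm.conv} holds for all solutions, we do not have to check that the limits are physical, nor that they are unique.

We first describe the response of one neuron to a given input. Let $x\leq V_F$, let $\beta$ be a continuous path with $\beta_0=0$, and let $y\geq0$ be non-decreasing and right-continuous. We allow $y(0)>0$. We define recursively
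\begin{equation}\label{tau}
\tau_k(x,\beta,y)=\inf\Big\{t\geq0:\ x+\beta_t+y(t)-e^tV_F\geq\ell\sum_{j<k}e^{\tau_j}\Big\},
\end{equation}
and we put
\begin{equation}\label{response}
M_t=\#\{k:\tau_k\leq t\},\qquad e^tX_t=x+\beta_t+y(t)-\ell\sum_{\tau_k\leq t}e^{\tau_k}.
\end{equation}
Let $\mathcal W$ be the law of the process $\beta$ of Subsection \ref{subs.scal}. The second part of the next lemma rests on the crossing property of Brownian motion, which is used for the same purpose in \cite{DIRT2}. We prove the lemma after the theorem.

\begin{lemma}\label{lem.response}
\begin{itemize}
\item[(i)] The pair \eqref{response} satisfies \eqref{rule}, and $X_0\geq\min\{x,V_R\}$. Conversely, every path satisfying \eqref{Z} and \eqref{rule} is given by \eqref{tau} and \eqref{response} with $x=X_0$.
\item[(ii)] Let $y_n\to y$ at all continuity points $t>0$ of $y$, and let $x\leq V_F$. For $\mathcal W$-almost every $\beta$ the following holds. If $x_n\to x$ and $\beta^n\to\beta$ locally uniformly, then $\tau_k(x_n,\beta^n,y_n)\to\tau_k(x,\beta,y)$ in $[0,\infty]$ for all $k$.
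\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.part}]
Suppose that $\Pp(\mathcal E_n>\eta)\geq\eta$ along a subsequence, for some $\eta>0$. We fix $T\geq1+\log\frac{V_F}{V_F-b}$ and move the origin of time of the $n$-th network to $t_n-T$. The bounds \eqref{pathwise} hold for each neuron, with $y$ replaced by $y_n=b\int e^rdm_n$. Averaging them over $i$ we obtain, for large $n$ and in the new time variable,
\[
\frac1n\sum_i\E|X_0^i|\leq C,\qquad b\,\E m_n(t)\leq\E y_n(t)\leq Ce^t,
\]
where $C$ does not depend on $T$.

Let $\Pi_n=\frac1n\sum_i\delta_{(X_0^i,\beta^i)}$. By these bounds the pairs $(\Pi_n,dm_n)$ are tight, for the weak topology in the first component and the vague topology on $[0,\infty)$ in the second. By Lemma \ref{lem.response}(i), $\mathcal E_n$ is a measurable function of this pair, and
\begin{equation}\label{fixed}
m_n(t)=\int M_t(x,\beta,y_n)\,d\Pi_n(x,\beta).
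\end{equation}
Passing to a subsequence and using Skorokhod's representation theorem, we may assume that $(\Pi_n,dm_n)$ converges almost surely to some $(\Pi,dm)$. We write $m(t)=dm([0,t])$ and $y(t)=b\int_{[0,t]}e^rdm$.

The paths $\beta^i$ are independent of each other and of the initial potentials. By the law of large numbers, $\Pi=\nu\otimes\mathcal W$ for a random probability measure $\nu$ on $(-\infty,V_F]$, and Fatou's lemma gives $\E\int|x|\,d\nu\leq C$. For the same reason we may assume, along a further subsequence, that almost surely $\sup_n\int(\beta_t^*)^2d\Pi_n<\infty$ for every $t$.

We now fix a realization, so that $y$ and $\nu$ are deterministic. Let $t>0$ be such that
\begin{equation}\label{good}
\Delta m(t)=0\qquad\text{and}\qquad\Pi(\tau_k=t)=0\ \text{ for all }k.
\end{equation}
This excludes only countably many times. By Lemma \ref{lem.response}(ii) and the extended continuous mapping theorem, the law of $(X_t,M_t)(\cdot,\cdot,y_n)$ under $\Pi_n$ converges weakly to the law of $(X_t,M_t)(\cdot,\cdot,y)$ under $\Pi$. By \eqref{pathwise} the second moments of $M_t$ under $\Pi_n$ are bounded. Hence \eqref{fixed} gives $m(t)=\int M_t\,d\Pi$, and by right-continuity this holds for all $t\geq0$.

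Thus, under $\Pi$, the pair $(X,M-M_0)$ is a solution in the sense of Definition \ref{def.sol}, and its initial first moment is at most $\int|x|\,d\nu+C$. By Theorem \ref{thm.reg}, $m$ is continuous at every $t\geq T$. Since $m(t)=\int M_t\,d\Pi$, all these times satisfy \eqref{good}. Monotone functions which converge pointwise to a continuous limit converge uniformly on compact intervals, and distribution functions do so on the whole line. Therefore
\[
\mathcal E_n\longrightarrow\mathcal E:=\sup_{v\leq V_F}\Big|\int_v^{V_F}\big(p(T,\cdot)-p_\infty\big)\Big|+\sup_{0\leq r\leq1}\Big|\int_T^{T+r}(N-N_\infty)\Big|.
\]

Both densities have mass one, so that
\[
\|p(T,\cdot)-p_\infty\|_{L^1}\leq2\int\min\big\{p_\infty,\|p(T,\cdot)-p_\infty\|_{L^\infty}\big\}\,dv.
\]
By Theorem \ref{thm.conv} there is thus $\eta'>0$, independent of $T$, such that $\mathcal E<\eta$ whenever $(1+\int|x|\,d\nu)e^{-\kappa T}\leq\eta'$. Markov's inequality gives
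\[
\eta\leq\Pp(\mathcal E\geq\eta)\leq Ce^{-\kappa T}/\eta',
\]
which is false for large $T$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.response}]
Let $U_t=x+\beta_t+y(t)-e^tV_F$ and $\lambda_k=\ell\sum_{j<k}e^{\tau_j}$. Since $\lambda_k\geq\ell(k-1)$, the number $M_t$ is finite. By \eqref{response}, or by \eqref{Z},
\[
e^t(X_t-V_F)=U_t-\lambda_{M_t+1}.
\]

(i) If the spike times are given by \eqref{tau}, then $t<\tau_{M_t+1}$ implies $X_t<V_F$. If moreover $t=\tau_{M_t}$, then by right-continuity $U_t\geq\lambda_{M_t}=\lambda_{M_t+1}-\ell e^t$, that is $X_t\geq V_R$. This also gives the bound on $X_0$. Conversely, \eqref{rule} and the identity above imply $U_t<\lambda_k$ for $t<\tau_k$, and $U_{\tau_k}\geq\lambda_{k+1}-\ell e^{\tau_k}=\lambda_k$. This is \eqref{tau}.

(ii) The $\tau_k$ are stopping times under $\mathcal W$. By the strong Markov property, almost surely
\begin{equation}\label{crossing}
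\limsup_{h\downarrow0}\frac{\beta_{\tau_k+h}-\beta_{\tau_k}}{h}=\infty\qquad\text{for all }k\text{ with }\tau_k<\infty.
\end{equation}
We fix such a path, and mark with $n$ the quantities associated with $(x_n,\beta^n,y_n)$. By monotonicity, $\limsup_ny_n(r_n)\leq y(r)$ if $r_n\to r$, and $\liminf_ny_n(t)\geq y(r)$ if $t>r$.

We argue by induction on $k$. If $\tau_{k-1}=\infty$, then $\tau_k^n\geq\tau_{k-1}^n\to\infty=\tau_k$. Otherwise $\lambda_k^n\to\lambda_k<\infty$. If $\tau_k^n\to r<\infty$ along a subsequence, then $U_r\geq\limsup U^n_{\tau_k^n}\geq\lambda_k$, and hence $r\geq\tau_k$. This shows that $\liminf_n\tau_k^n\geq\tau_k$.

If $\tau_k<\infty$, then by \eqref{crossing} there are times $t>\tau_k$ arbitrarily close to $\tau_k$ with
\[
x+\beta_t+y(\tau_k)-e^tV_F>\lambda_k.
\]
For each of them $U_t^n>\lambda_k^n$ when $n$ is large. Therefore $\limsup_n\tau_k^n\leq\tau_k$.
\end{proof}

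\end{document}
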